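# Exactness and purity of higher discriminants

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a projective map $f:Y\to X$ of smooth complex varieties, Migliorini and Shende bound the singular support of $Rf_*\mathbb Q$ by the conormal varieties of the higher discriminants of $f$. We prove that this bound is an equality when $\omega_Y$ is relatively generated, and that a single intersection complex then attains it. When $K_Y$ is relatively semiample and $f$ is surjective, we prove that the ordinary discriminant is a divisor $D$. Moreover, all proper supports in the decomposition theorem then occur in the characteristic cycle of $D$. These results follow from a theorem on arbitrary projective maps, which confines any failure to the base locus of canonical or pluricanonical forms.

## 1. Introduction

Throughout, $f:Y\to X$ is a projective morphism of smooth irreducible complex varieties, $n=\dim Y$, $d=\dim X$ and $\bar Y=f(Y)$. For a closed subvariety $S\subset X$, we write $T^*_SX$ for the closure of the conormal bundle of its smooth locus. Put
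$$Z_f=\{(f(y),\xi)\in T^*X:\ y\in Y,\ \xi\circ df_y=0\},\qquad \Delta^i(f)=\{x:\dim (Z_f)_x\ge i\}.$$
For $i\geq1$, the *higher discriminant* $\Delta^i(f)$ is the set of $x$ such that no $(i-1)$-dimensional subspace of $T_xX$ is transverse to $f$. A *discriminant component* is a codimension $i$ component of $\Delta^i(f)$, for some $i\ge0$.

### 1.1. Previous results

Migliorini and Shende [MS] prove
$$SS(Rf_*\mathbb Q)\ \subseteq\ \bigcup_S T^*_SX\ \subseteq\ Z_f, \tag{1}$$
where $S$ runs over the discriminant components. Hence every support in the decomposition theorem is a discriminant component. So is every subvariety occurring in the characteristic cycle $CC(f_*\mathbf 1_Y)$. Three questions remain.

*Is the first inclusion an equality?* This is classical for finite maps, and for maps to a curve with isolated critical points. It is false in general. Corrêa, Kollár, Schreieder and Wang [CK, SW, CKSW] constructed maps with singular fibres for which even the sheaves $R^kf_*\mathbb Z$ are locally constant, disproving a conjecture of [FK]. For Lagrangian fibrations, upper bounds are given in [MS] and, together with a general support theorem, in [dCKS].

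*Is the second inclusion an equality?* This is asserted in [MS, Theorem C]. The proof there treats $Z_f$ as Lagrangian, whereas a priori it is only isotropic, and this step is not formal (Example 7.4). The recent paper [dCKS] uses only the $d$-dimensional components of $Z_f$. For Albanese maps, equality implies that the one-forms with zeros form a finite union of linear spaces. That consequence is known for finite Albanese maps [DHL], for good minimal models, and in dimension at most three [DHLW].

*Where can the discriminant components lie?* Even the purity of $\Delta^1(f)$ is delicate. It is a divisor for finite covers (Zariski–Nagata), for families of curves [Do, Ra], and for Lagrangian fibrations [HO]. Mumford [Mu] showed that purity fails for flat maps in general; see [Kä] for codimension bounds.

### 1.2. New results

We allow a *boundary* $B=\sum b_iB_i$ on $Y$, with simple normal crossing support and rational coefficients $0<b_i<1$. The main case is $B=0$. Let $Y_{(y)}$ be the intersection of the $B_i$ through $y$, or $Y$ if there are none. For a subset $Y'\subset Y$ put
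$$Z(Y')=\{(f(y),\xi):\ y\in Y',\ \xi\circ df_y \text{ vanishes on } T_yY_{(y)}\},\qquad Z=Z(Y).$$
Thus $Z\supseteq Z_f$, with equality if $B=0$. Define $\Delta^i$ and the discriminant components using $Z$. Let $D=\Delta^1$ be the ordinary discriminant.

Let $\mathbb L_f$ be the local system $R^{\,n-\dim\bar Y}f_*\mathbb Q$ on a smooth dense open subset of $\bar Y$. Its stalk is the middle cohomology of a general fibre.

**Theorem 1.** *Suppose that $K_Y+B$ is $f$-semiample.*

1. *The set $Z$ is the union of the conormal varieties of the discriminant components, and it is connected in codimension one.*
2. *If $f$ is surjective, then $D$ is empty or of pure codimension one, and*
$$Z\subseteq T^*_XX\cup SS(\mathbb Q_D).$$
3. *If $B=0$ and $f^*f_*\omega_Y\to\omega_Y$ is surjective, then*
$$SS\big(IC_{\bar Y}(\mathbb L_f)\big)=SS(Rf_*\mathbb Q)=\bigcup_S T^*_SX=Z_f .$$

Part 3 turns (1) into an equality. It also shows that the monodromy of the smooth fibres determines all higher discriminants. It applies whenever $\omega_Y$ is trivial locally over $X$. This includes all projective Lagrangian fibrations and Hitchin systems with smooth total space, and projective crepant resolutions of Gorenstein subvarieties of $X$.

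Parts 1 and 2 apply when $K_Y+B$ is $f$-nef and $f$-big, by the basepoint-free theorem. Under relative abundance, $f$-nef suffices. (A proof of log abundance is announced in [OA]; we do not use it.) They also apply to every $f$ with $Y$ quasi-projective, at the cost of enlarging $D$: take $B$ to be one half of a smooth, sufficiently ample divisor.

The next theorem has no positivity hypothesis. Let $\Sigma\subset Y$ be the stable base locus of $K_Y+B$ relative to $X$, and $\Sigma_1$ the relative base locus of $\omega_Y$. Let $D_1$ be the union of the codimension one components of $D$.

For a closed conic set $C\subset T^*X$ and a hypersurface $H$ with local equation $h$, define
$$C^H=\Big\{\lim_k\big(x_k,\ \xi_k+\lambda_k\tfrac{dh}{h}(x_k)\big):\ (x_k,\xi_k)\in C,\ x_k\notin H,\ \lambda_k\to0\Big\}.$$
This set is independent of $h$, and depends only on the part of $C$ over $X\setminus H$.

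**Theorem 2.** *For every $f$ and $B$ there is a canonically defined, possibly empty, union $\Lambda$ of $d$-dimensional components of $Z$ with the following properties.*

* **(a)** *$Z(Y\setminus\Sigma)\subseteq\Lambda$.*
* **(b)** *For each $x\in X$, every component of $\Lambda$ through $(x,0)$ is joined to $T^*_{\bar Y}X$ by a chain of components of $\Lambda$ in which consecutive members meet in dimension $d-1$ at $(x,0)$.*
* **(c)** *$\Lambda\subseteq\Lambda^H$ for every hypersurface $H\not\supseteq\bar Y$. If $f$ is surjective, then $\Lambda\subseteq T^*_XX\cup SS(\mathbb Q_{D_1})$.*
* **(d)** *If $B=0$, then $\Lambda$ depends only on the birational class of $Y$ over $X$, and $Z(Y\setminus\Sigma_1)\subseteq SS(IC_{\bar Y}(\mathbb L_f))$.*

For any surjective $f$, a support $S\neq X$ therefore satisfies one of two conditions. Either $T^*_SX$ is a component of $SS(\mathbb Q_{D_1})$, or all critical points of a general covector in $T^*_SX$ lie in $\Sigma$.

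**Corollary 3.** *Let $f$ be surjective and let $K_Y+B$ be $f$-semiample. Fix an algebraic Whitney stratification of $X$, with connected strata, in which $D$ is a union of strata.*

1. *For every discriminant component $S\neq X$, and hence for every support $S\ne X$ of $Rf_*\mathbb Q$, the variety $T_S^*X$ occurs in $CC(\mathbf 1_D)$. In particular, $S$ is the closure of a stratum.*
2. *For every local system $L$ of abelian groups on $Y$, each $R^kf_*L$ is locally constant on the strata.*
3. *Every submanifold of $X$ transverse to the strata is transverse to $f$.*

For example, if $D$ has simple normal crossings, then every proper support is a component of an intersection of components of $D$. No information about the singular fibres is needed.

**Corollary 4.** *Let $f$ be surjective, let $B=0$, and let $K_Y$ be $f$-semiample.*

1. *If $f$ is smooth over the complement of a closed set of codimension at least two, then $f$ is smooth.*
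2. *If $f':Y'\to X$ satisfies the same hypotheses and $Y'$ is birational to $Y$ over $X$, then $\Delta^i(f')=\Delta^i(f)$ for all $i$.*
3. *If $\omega_Y$ is $f$-generated, then $f$ is smooth over a neighbourhood of $x$ if and only if $\mathbb L_f$ extends to a local system near $x$.*

Thus the conjecture of [FK], although false in general, holds for algebraic families with relatively generated canonical bundle. Rational cohomology in the middle degree already detects every singular fibre.

To my knowledge, these statements are new apart from special cases such as those in §1.1.

### 1.3. Method

We attach to a pluricanonical form the support of a cyclic submodule of the associated graded of a Hodge module. The use of cyclic covers, Koszul complexes and Hodge modules to obtain modules supported *inside* $Z_f$ is due to Viehweg–Zuo [VZ] and Popa–Schnell [PS1, PS2]. For the boundary we use adapted differentials, as in [CP]. Restricting Koszul cohomology to the zero scheme of a one-form is an idea related to [Sc].

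The new steps are a matching lower bound for these supports (Proposition 5.1), and two constraints on them that come from the lowest Hodge piece (Propositions 4.2 and 4.3).

## 2. Preliminaries

We first record the part of [MS] that we need.

**Lemma 2.1.** *The set $Z$ is closed, conic and isotropic, and $\operatorname{codim}\Delta^i\ge i$. The $d$-dimensional components of $Z$ are exactly the $T^*_SX$ with $S$ a discriminant component.*

*Proof.* The set $Z$ is the union of the sets $Z_{f|T}$ over the closed strata $T$ of $(Y,B)$, including $T=Y$. Each $Z_{f|T}$ is the proper image of
$$\{(y,\xi)\in T\times_XT^*X:\ \xi\circ d(f|_T)_y=0\},$$
and the tautological one-form of $T^*X$ pulls back to zero on this set. By generic smoothness, $Z$ is isotropic. Hence $\dim Z\le d$, and the $d$-dimensional components of $Z$ are conormal varieties.

The sets $\Delta^i$ are closed by semicontinuity of fibre dimension, and $\dim\Delta^i+i\le d$. If $T_S^*X\subseteq Z$ and $\operatorname{codim}S=i$, then $S\subseteq\Delta^i$, so $S$ is a component of $\Delta^i$. Conversely, let $S$ be a codimension $i$ component of $\Delta^i$. Then $Z|_S$ has a $d$-dimensional component dominating $S$, and this must be $T^*_SX$. ∎

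We also use two standard results. By [KS, Proposition 5.4.4], every local system $L$ on $Y$ satisfies
$$SS(Rf_*L)\subseteq Z_f. \tag{2}$$
By [Gi, Theorem 3.2], the characteristic variety of $\mathcal O_X(*H)$ is $(T^*_XX)^H$. This equals $SS(j_!\mathbb Q)$ for $j:X\setminus H\hookrightarrow X$. The triangle $j_!\mathbb Q\to\mathbb Q_X\to\mathbb Q_H$ then gives
$$(T^*_XX)^H=T^*_XX\cup SS(\mathbb Q_H). \tag{3}$$

## 3. The characteristic variety of a top form

In §§3–5 we assume that $X$ is affine, and put $A=\mathcal O(T^*X)=\Gamma(X,\operatorname{Sym}T_X)$.

Let $g:W\to X$ be projective, with $W$ smooth and irreducible of dimension $n$. Put $\bar W=g(W)$ and $P=W\times_XT^*X$. We use the same symbol for a bundle on $W$ and its pullback to $P$.

The bundle $\Omega^1_W$ on $P$ has the tautological section $\alpha(w,\xi)=\xi\circ dg_w$. Consider the Koszul complex on $P$, placed in degrees $-n,\dots,0$, and its hypercohomology:
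$$\mathcal K_g=\big[\mathcal O_P\xrightarrow{\alpha\wedge}\Omega^1_W\xrightarrow{\alpha\wedge}\cdots\xrightarrow{\alpha\wedge}\Omega_W^n\big],\qquad G_g=\mathbb H^0(P,\mathcal K_g).$$
Give $\Omega_W^{n-j}\otimes g^*\operatorname{Sym}^kT_X$ degree $j+k$. Then $G_g$ is a nonnegatively graded $A$-module, and
$$(G_g)_0=H^0(W,\omega_W). \tag{4}$$
Since $W$ is integral, (4) is a torsion-free $\mathcal O(\bar W)$-module.

For $u\in H^0(W,\omega_W)$, define the closed conic set
$$\Lambda(u)=\operatorname{Supp}(Au)\subseteq T^*X,$$
where $Au$ is the submodule of $G_g$ generated by $u$. Its formation commutes with restriction to affine open subsets of $X$.

**Lemma 3.1.**

1. *Let $J\subset\mathcal O_P$ be the ideal generated by the coefficients of $\alpha$. If the germ of $u$ at $(w,\xi)$ is not in $J\omega_W$, then $(g(w),\xi)\in\Lambda(u)$.*
2. *Let $E\subseteq\Omega^1_W$ be a locally free subsheaf of rank $n$ on $W$. Suppose that $\alpha$ comes from $\beta\in\Gamma(P,E)$, and that $u\in H^0(W,\det E)$. Then $\Lambda(u)$ lies in the image in $T^*X$ of the zero locus of $\beta$.*
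3. *Let $\mu:W'\to W$ be projective, surjective and generically finite, with $W'$ smooth and irreducible. Then $\Lambda(\mu^*u)=\Lambda(u)$.*

*Proof.* (1) The map $\mathcal K_g\to\mathcal H^0(\mathcal K_g)=\omega_W/J\omega_W$ induces an $A$-linear map from $G_g$ to the stalk of $\omega_W/J\omega_W$ at $(w,\xi)$. The image of $u$ is nonzero. An element of $A$ that kills $u$ is therefore not a unit at $(w,\xi)$, so it vanishes at $(g(w),\xi)$.

(2) Place $(\bigwedge^\bullet E,\beta\wedge)$ in degrees $-n,\dots,0$. It maps to $\mathcal K_g$, and $u$ comes from its $\mathbb H^0$. This complex is exact away from the zero locus of $\beta$. The image of that locus in $T^*X$ is closed, and the hypercohomology is supported on it.

(3) Pullback of forms gives an $A$-linear map $G_g\to G_{g\mu}$ sending $u$ to $\mu^*u$.

For a map in the other direction, write $\mathcal K_g\cong\omega_W\otimes\mathcal C$. Here $\mathcal C=\bigwedge^\bullet T_W$, with differential given by contraction with $\alpha$. Similarly write $\mathcal K_{g\mu}\cong\omega_{W'}\otimes\mathcal C'$. The differential $d\mu$ gives a chain map $\mathcal C'\to\mu^*\mathcal C$, which is the identity in degree zero. The projection formula and the trace, base changed along the flat map $P\to W$, give
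$$R\mu_*\mathcal K_{g\mu}\longrightarrow R\mu_*\omega_{W'}\otimes\mathcal C\longrightarrow\omega_W\otimes\mathcal C .$$
The resulting $A$-linear map $G_{g\mu}\to G_g$ sends $\mu^*u$ to $(\deg\mu)u$. Hence $u$ and $\mu^*u$ have the same annihilator. ∎

## 4. Constraints from Hodge theory

We use right $\mathcal D$-modules and the following results of Saito [Sa1]. See [Sa2, §4] for the algebraic setting.

**(H1)** The module $\mathcal H^0g_+\omega_W$ underlies a polarizable pure Hodge module whose perverse sheaf is ${}^p\mathcal H^0(Rg_*\mathbb Q[n])$. The filtered direct image is strict [Sa1, 5.3.1]. After shifting the index of the Hodge filtration, Laumon's formula gives $F_{-1}=0$ and an isomorphism of graded $A$-modules
$$\operatorname{gr}^F\mathcal H^0g_+\omega_W\cong G_g$$
([La]; see also [PS1, PS2]). A pure Hodge module is a direct sum of Hodge modules with strict support, compatibly with $F$.

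**(H2)** The associated graded of a nonzero pure Hodge module on $X$ is a Cohen–Macaulay $A$-module of pure dimension $d$ [Sa1, 5.1.13]. Its support is the singular support of the underlying perverse sheaf [KS, Theorem 11.3.3].

**(H3)** Let $(M,F)$ underlie a pure Hodge module with strict support not contained in $\{h=0\}$. Let $N$ be its direct image under the graph embedding $X\to X\times\mathbb A^1_t$ of $h$, and let $V_\bullet N$ be the Kashiwara–Malgrange filtration. A section of $V_{<0}N$ that lies in $F_pN$ over $\{t\ne0\}$ lies in $F_pN$. Moreover,
$$F_pN=\sum_{j\ge0}(F_{p-j}N\cap V_{<0}N)\,\partial_t^{\,j}$$
[Sa1, 3.2.1–3.2.3, 5.1.6].

From now on, $M$ is the summand of $\mathcal H^0g_+\omega_W$ with strict support $\bar W$. Its perverse sheaf is $IC_{\bar W}(\mathbb L_g)$. The other summands have $F_0=0$, because (4) is torsion-free. Fix $0\neq u\in H^0(W,\omega_W)$. Then
$$u\in F_0M,\qquad Au\subseteq\operatorname{gr}^FM.$$

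**Proposition 4.1.** *The set $\Lambda(u)$ is a union of irreducible components of $SS(IC_{\bar W}(\mathbb L_g))$, and it contains $T^*_{\bar W}X$.*

*Proof.* Every associated prime of $Au$ is an associated prime of $\operatorname{gr}^FM$. By (H2), the latter are the generic points of the singular support. This proves the first assertion.

If a function on $X$ vanishes on the projection of $\Lambda(u)$, then a power of it kills $u$. By torsion-freeness, the function vanishes on $\bar W$. So some component of $\Lambda(u)$ dominates $\bar W$. Being a conormal variety, this component is $T^*_{\bar W}X$. ∎

**Proposition 4.2.** *Every component of $\Lambda(u)$ through $(x,0)$ is joined to $T^*_{\bar W}X$ by a chain of components of $\Lambda(u)$ in which consecutive members meet in dimension $d-1$ at $(x,0)$.*

*Proof.* We may assume $x\in\bar W$. A closed conic set has closed image in $X$. After shrinking $X$, we may therefore assume that $(x,0)$ lies on every component of $\Lambda(u)$, and on every component of the intersection of any two of them.

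Let $\Lambda_1$ be the union of the components that can be joined to $T^*_{\bar W}X$, and $\Lambda_2$ the union of the others. Then $\Theta=\Lambda_1\cap\Lambda_2$ has dimension at most $d-2$.

Let $\mathcal G$ be the coherent sheaf on $T^*X$ defined by $G_g$. Define a section $u_2$ of $\mathcal G$ on $T^*X\setminus\Theta$ by
$$u_2=u\ \text{ off }\Lambda_1,\qquad u_2=0\ \text{ off }\Lambda_2.$$
The two definitions agree on the overlap, where $u$ vanishes. By (H2), $\mathcal G$ has depth at least two along $\Theta$. So $u_2$ extends uniquely to an element of $G_g$.

The grading of $G_g$ is an action of $\mathbb G_m$ on $\mathcal G$. The section $u$ and the sets $\Lambda_1,\Lambda_2$ are invariant, so $u_2$ is invariant by uniqueness. Thus $u_2\in(G_g)_0$.

The support of $u_2$ lies in $\Lambda_2$, whose image is a proper closed subset of $\bar W$. Since (4) is torsion-free, $u_2=0$. Hence $u$ vanishes off $\Lambda_1$, and $\Lambda_2$ is empty. ∎

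**Proposition 4.3.** *If $h\in\mathcal O(X)$ and $H=\{h=0\}$ does not contain $\bar W$, then $\Lambda(u)\subseteq\Lambda(u)^H$.*

*Proof.* Let $N$ be as in (H3). Then
$$N=\bigoplus_{j\ge0}M\otimes\partial_t^j,\qquad F_pN=\bigoplus_{j\geq 0}F_{p-j}M\otimes\partial_t^j,\qquad \operatorname{gr}^FN=(\operatorname{gr}^FM)[\tau],$$
where $\tau$ is the symbol of $\partial_t$. Let $\lambda$ be the symbol of $t\partial_t$. For a vector field $v$ on $X$, let $v_M$ denote its action on the coefficients in $\operatorname{gr}^FM$. The formulas for a graph embedding show that, on $\operatorname{gr}^FN$,
$$v\ \text{ acts as }\ v_M-v(h)\tau,\qquad \lambda\ \text{ acts as }\ h\tau. \tag{5}$$

Both $\mathcal D_X$ and $t\partial_t$ preserve $V_{<0}N$. Hence $G'=\operatorname{gr}^FV_{<0}N$ is an $A[\lambda]$-submodule of $\operatorname{gr}^FN$.

The module $G'$ has no $h$-torsion. Indeed, suppose that the class of an element of $F_pN\cap V_{<0}N$ is killed by a power of $h$. Since $N$ is supported on $\{t=h\}$, that element lies in $F_{p-1}N$ over $\{t\neq0\}$. By (H3) it lies in $F_{p-1}N$, so its class is zero.

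Since $F_{-1}N=0$, the formula in (H3) gives $F_0N\subseteq V_{<0}N$. Thus $\tilde u=u\otimes1$ belongs to $G'$. It follows that
$$\Gamma=\operatorname{Supp}(A[\lambda]\tilde u)\subseteq T^*X\times\mathbb A^1_\lambda$$
has no component inside $\{h=0\}$. So $\Gamma$ is the closure of $\Gamma\cap\{h\ne0\}$, in both the Zariski and the classical topology.

By (5), after inverting $h$, the element $v+\lambda v(h)/h$ acts as $v_M$. Hence, if $a(x,\xi)\in A$ kills $u$, then $a(x,\xi+\lambda\,dh/h)$ kills $\tilde u$ over $\{h\neq0\}$. Therefore
$$\Gamma\cap\{h\ne0\}\subseteq\{(x,\xi,\lambda):\ (x,\xi+\lambda\,dh/h)\in\Lambda(u)\}.$$
Taking limits gives $\Gamma\cap\{\lambda=0\}\subseteq\Lambda(u)^H\times\{0\}$.

Finally, setting $\tau=0$ defines a map $\operatorname{gr}^FN\to\operatorname{gr}^FM$. By (5), it is $A$-linear and kills all multiples of $\lambda$. It sends $\tilde u$ to $u$. So if $b(x,\xi,\lambda)$ kills $\tilde u$, then $b(x,\xi,0)$ kills $u$. This says that $\Lambda(u)\times\{0\}\subseteq\Gamma$, which completes the proof. ∎

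## 5. Roots of pluricanonical forms

Let $m>0$ be such that $mB$ is integral, and let $0\ne s\in H^0(Y,\mathcal O_Y(m(K_Y+B)))$. Let $Y_s$ be the open set where $s$ generates this line bundle. We also regard $s$ as a rational $m$-canonical form.

A *root* of $s$ is a pair $(\pi,u)$ such that:

* $\pi:W\to Y$ is projective, surjective and generically finite, with $W$ smooth and irreducible;
* $u\in H^0(W,\omega_W)$ satisfies $u^{\otimes m}=\pi^*s$ as rational pluricanonical forms.

Any two roots pull back to a common such cover, on which they differ by a root of unity. By Lemma 3.1(3), the set $\Lambda(s):=\Lambda(u)$, formed with $g=f\pi$, does not depend on the root.

**Proposition 5.1.** *Roots exist, and $Z(Y_s)\subseteq\Lambda(s)\subseteq Z$.*

*Proof.* **Existence and the upper bound.** Cover $Y$ by finitely many charts with étale coordinates $y_1,\dots,y_n$, such that each $B_i$ meeting a chart is the divisor of one coordinate. In a chart, write $B=\sum c_j\operatorname{div}(y_j)$ with $0\le c_j<1$. Also write $s=\varphi\eta^{\otimes m}$, with $\varphi$ a rational function and $\eta$ a rational $n$-form.

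Choose a finite extension of $\mathbb C(Y)$ that contains $\varphi^{1/m}$ and an $m$-th root $z_j$ of each coordinate $y_j$ of each chart. Let $\pi:W\to Y$ be a projective resolution of the normalization of $Y$ in this field. Put $u=\varphi^{1/m}\pi^*\eta$.

Over each chart the functions $z_j$ are regular, since $W$ is normal. As $m(1-c_j)$ is a positive integer, the forms
$$e_j=z_j^{-mc_j}\pi^*dy_j=m\,z_j^{\,m(1-c_j)-1}dz_j$$
are regular. They freely generate a subsheaf $E\subseteq\Omega^1_W$ over the chart. This subsheaf is generated by $\pi^*\Omega_Y^1$ together with those $e_j$ for which $c_j>0$.

Replacing a boundary equation $y_j$ by $\epsilon y_j$, with $\epsilon$ a unit, replaces $e_j$ by a unit multiple of
$$\epsilon e_j+z_j^{m(1-c_j)}\pi^*d\epsilon.$$
Hence the sheaves $E$ agree on overlaps, and they glue.

The $m$-th power of $e_1\wedge\dots\wedge e_n$ is the pullback of a local generator of $\mathcal O_Y(m(K_Y+B))$. So $u=\psi\,e_1\wedge\dots\wedge e_n$ with $\psi^m$ regular, and therefore with $\psi$ regular. Thus $u\in H^0(W,\det E)$. In particular, $(\pi,u)$ is a root.

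Write $\xi\circ df=\sum a_j\,dy_j$, where the $a_j$ are local functions on $Y\times_XT^*X$. Then
$$\alpha=\sum_j a_jz_j^{mc_j}e_j .$$
As a section of $E$, this vanishes exactly where $a_j=0$ for every $j$ with $c_j=0$ or $y_j\ne0$. That is the condition that $\xi\circ df_y$ vanish on $T_yY_{(y)}$. Lemma 3.1(2) now gives $\Lambda(s)\subseteq Z$.

**The lower bound.** Let $y\in Y_s$, and suppose that $\xi\circ df_y$ vanishes on $T_yY_{(y)}$. We construct a root adapted to $y$.

Choose étale coordinates centred at $y$, on a neighbourhood $U$, such that
$$B|_U=\sum_{j\le k}c_j\operatorname{div}(y_j),\qquad s=\epsilon\prod_{j\le k}y_j^{-mc_j}\,(dy_1\wedge\dots\wedge dy_n)^{\otimes m},$$
with $0<c_j<1$ and $\epsilon$ a unit. The equations $z_j^m=y_j$ for $j\le k$, together with $\psi^m=\epsilon$, define a nonsingular finite cover of $U$. It has étale coordinates $z_1,\dots,z_k,y_{k+1},\dots,y_n$.

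Choose a point $w$ over $y$, and let $W^\circ$ be the connected component containing it. Normalize $Y$ in $\mathbb C(W^\circ)$ and take a projective resolution that is an isomorphism over $W^\circ$. This gives a new cover $\pi:W\to Y$. The rational form
$$u=m^k\psi\prod_{j\le k}z_j^{\,m(1-c_j)-1}\;dz_1\wedge\dots\wedge dz_k\wedge dy_{k+1}\wedge\dots\wedge dy_n$$
satisfies $u^{\otimes m}=\pi^*s$. It becomes regular on a common cover of $W$ and the root constructed above. Taking the trace shows that $u$ is regular on $W$. So $(\pi,u)$ is a root.

Near $(w,\xi)$ we have
$$\alpha=\sum_{j\le k}m\,a_jz_j^{m-1}dz_j+\sum_{j>k}a_j\,dy_j .$$
Let $\eta_1,\dots,\eta_d$ be fibre coordinates on $T^*X$ centred at $\xi$. For $j>k$ we have $a_j(y,\xi)=0$, so $a_j\in(y_1,\dots,y_n,\eta_1,\dots,\eta_d)$. Hence, in the local ring of $P$ at $(w,\xi)$,
$$J\subseteq(z_1^{m-1},\dots,z_k^{m-1},\ y_{k+1},\dots,y_n,\ \eta_1,\dots,\eta_d).$$
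Since $mc_j\ge1$, every exponent $m(1-c_j)-1$ is at most $m-2$. So the coefficient of $u$ does not belong to this monomial ideal. By Lemma 3.1(1), $(f(y),\xi)\in\Lambda(u)=\Lambda(s)$. ∎

## 6. Proofs of the main results

### Proof of Theorem 2

For an affine open set $U\subseteq X$, put $\Lambda_U=\bigcup_s\Lambda(s)$. The union runs over all $m>0$ with $mB$ integral and all nonzero sections $s$ of $m(K_Y+B)$ on $f^{-1}(U)$. By Propositions 4.1 and 5.1, each $\Lambda(s)$ is a union of $d$-dimensional components of $Z|_U$. Hence so is $\Lambda_U$.

Let $s'$ be a section over a principal open set $U_a$. Then $a^{mk}s'$ extends over $U$ for large $k$. Over $U_a$, this operation multiplies a root by the unit $a^k$, which does not change its support. Therefore $\Lambda_{U_a}=\Lambda_U|_{U_a}$. So the sets $\Lambda_U$ glue to a union $\Lambda$ of $d$-dimensional components of $Z$.

(a) If $y\notin\Sigma$, then $y\in Y_s$ for some section $s$ over an affine neighbourhood of $f(y)$. Apply Proposition 5.1.

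(b) Locally over $X$, each component of $\Lambda$ is a component of some $\Lambda(s)$. Apply Proposition 4.2, noting that $\bar W=\bar Y$ for every root.

(c) The first assertion follows from Proposition 4.3, applied on affine open sets where $H$ is principal.

Now let $f$ be surjective. Let $T^*_SX$ be a component of $\Lambda$ with $S\ne X$, and let $x\in S$. In the chain given by (b), the neighbour $T^*_{S'}X$ of the zero section meets it in dimension $d-1$ at $(x,0)$. This intersection is $S'$. So $S'$ is a divisor through $x$, and $S'\subseteq D$ because $T^*_{S'}X\subseteq Z$. Hence $x\in D_1$.

Thus, over $X\setminus D_1$, the set $\Lambda$ lies in the zero section. If $D_1$ is empty, we are done. Otherwise the first assertion and (3) give
$$\Lambda\subseteq\Lambda^{D_1}\subseteq(T^*_XX)^{D_1}=T^*_XX\cup SS(\mathbb Q_{D_1}).$$

(d) Two smooth varieties that are projective and birational over $X$ have the same pluricanonical forms over each open subset of $X$. A root of such a form can be chosen to dominate both varieties. So they define the same $\Lambda$.

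If $y\notin\Sigma_1$, choose a section $u$ of $\omega_Y$ over an affine neighbourhood of $f(y)$, with $u(y)\ne0$. Apply Lemma 3.1(1) and Proposition 4.1 with $g=f$. They give
$$Z(\{y\})\subseteq\Lambda(u)\subseteq SS(IC_{\bar Y}(\mathbb L_f)).\qquad∎$$

### Proof of Theorem 1

Here $\Sigma=\emptyset$, so $\Lambda=Z$ by Theorem 2(a). Part 1 follows from Lemma 2.1 and Theorem 2(b).

If $f$ is surjective, Theorem 2(c) gives $Z\subseteq T^*_XX\cup SS(\mathbb Q_{D_1})$. In particular, $Z$ has no nonzero covectors over $X\setminus D_1$. So $D=D_1$, which proves part 2.

In part 3 we have $\Sigma_1=\emptyset$. By the decomposition theorem, $IC_{\bar Y}(\mathbb L_f)$ is a summand of $Rf_*\mathbb Q[n]$. Theorem 2(d) and (2) give
$$Z_f\subseteq SS(IC_{\bar Y}(\mathbb L_f))\subseteq SS(Rf_*\mathbb Q)\subseteq Z_f.$$
Together with part 1, this proves part 3. ∎

### Proof of Corollary 3

Complex Whitney stratifications are $\mu$-stratifications [Te, Tr]. Let $C$ be the union of the conormal bundles of the strata. By [KS, Proposition 8.4.1], a bounded complex has locally constant cohomology sheaves on the strata if and only if its singular support lies in $C$. Theorem 1(2) therefore gives
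$$Z\subseteq T^*_XX\cup SS(\mathbb Q_D)\subseteq C.$$

This proves part 3 and, together with (2), part 2. Since $D$ is a hypersurface, $\mathbb Q_D[d-1]$ is perverse. Hence every component of $SS(\mathbb Q_D)$ occurs with nonzero coefficient in $CC(\mathbf 1_D)$. Part 1 now follows from Lemma 2.1, since the conormal variety of any support lies in $SS(Rf_*\mathbb Q)\subseteq Z$. ∎

### Proof of Corollary 4

Part 1 follows from Theorem 1(2). Part 2 follows from Theorem 2(d), since $Z_f=\Lambda=Z_{f'}$.

For part 3, suppose that $\mathbb L_f$ extends near $x$. Then $IC_X(\mathbb L_f)$ is a shifted local system there. By Theorem 1(3), $Z_f$ is the zero section near $x$, so $f$ is smooth over a neighbourhood of $x$. The converse is Ehresmann's theorem. ∎

## 7. Sharpness and limits

**Example 7.1 (positivity is needed).** For the blow-up of the origin in $X=\mathbb A^2$, we have $Z_f=T^*_XX\cup T^*_0X$. So $D$ is a point, and $Z_f$ is not connected in codimension one.

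It does not help to assume that $f$ is flat with general fibre of general type (compare [Mu]). Let $F$ be a smooth surface of general type containing a smooth rational curve. Blow up $F\times\mathbb A^2$ along $\operatorname{Bl}_0\mathbb A^2\subset\mathbb P^1\times\mathbb A^2\subset F\times\mathbb A^2$. The resulting map to $\mathbb A^2$ has two-dimensional fibres, so it is flat. It is smooth away from the origin, and its central fibre is connected and reducible.

**Example 7.2 (coefficient one is not allowed).** In the blow-up of the plane, let $B$ be the strict transform of a line $\ell$ through the origin, taken with coefficient one. Then $K_Y+B$ is trivial and $D=\ell$. But $T^*_0X\subseteq Z$, while $SS(\mathbb Q_\ell)=T^*_\ell X$. So Theorem 1(2) fails.

**Example 7.3 (semiampleness does not suffice for Theorem 1(3)).** Let $C$ be an elliptic curve with a point $\epsilon$ of order two. Let $Y$ be the quotient of $C\times\mathbb A^1$ by $(c,z)\mapsto(c+\epsilon,-z)$, and let $f=z^2$. Then $2K_Y$ is trivial and all $R^kf_*\mathbb Q$ are constant, but the central fibre is double.

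**Example 7.4 (pure dimensionality is not formal).** Let
$$S=\{w_0x_2=w_1x_1^2\}\subset\mathbb P^1\times\mathbb A^2.$$
We determine the covectors of $\mathbb A^2$ whose pullback lies in the conormal variety of $S$ at some point.

In the chart $wx_2=x_1^2$, the conormal line at a smooth point is spanned by $x_2\,dw+w\,dx_2-2x_1\,dx_1$. Over the singular point, the conormal variety is
$$\{a\,dw+b\,dx_2+c\,dx_1:\ c^2=4ab\}.$$
In the chart $x_2=vx_1^2$, the conormal line is spanned by $dx_2-2vx_1\,dx_1-x_1^2\,dv$.

The covectors in question therefore form the zero section together with the single line $\mathbb C\,dx_2$ over the origin. So the proper direct image of a conic Lagrangian variety need not be Lagrangian.

**Limits.** Example 7.4 is not a counterexample to [MS, Theorem C], because $S$ is singular. I do not decide whether $Z_f$ has pure dimension for every projective map of smooth varieties. Theorem 2(a) shows that a smaller component could arise only from critical points in the relative stable base locus of $K_Y$. Singular $Y$ and positive characteristic are not treated here.
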